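\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\step}[1]{\medskip\noindent\textbf{\emph{#1}}}

\title{Ahlfors regularity and dimension of the irrigated measure\\ in a branched transport problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
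We study a branched transport functional whose boundary measure is penalized in a negative Sobolev norm. It is a reduced model for flux patterns in type-I superconductors, and Conti, Otto and Serfaty conjectured that the boundary measure of a minimizer has dimension $8/5$. We prove this conjecture with no a priori assumption. More generally, we determine the dimension for every space dimension $d$ and every Sobolev exponent $s\in(0,1)$. Whenever it is smaller than $d$, the boundary measure is Ahlfors regular and the energy near the boundary obeys the conjectured scaling law.
\end{abstract}

\section{Introduction}

A weak magnetic field crosses a plate of type-I superconducting material through thin tubes, which branch as they approach the faces of the plate. At the level of energy scaling laws this picture was justified in \cite{CKO,CCKO,COS}. In the regime where the flux reaches the faces uniformly, the Ginzburg--Landau energy converges to a branched transport functional \cite{CGOS}. For weaker fields the flux on the faces is no longer uniform. In the reduced model considered for the cross-over in \cite{DGR}, the boundary condition is therefore replaced by a penalization. This paper describes the boundary measure selected by that model.

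We use the setting of Cosenza, Goldman and Koser \cite{CGK} (see Section \ref{sec:energy} for precise definitions). Let $d\ge1$, $s\in(0,1)$, $T>0$ and $\Tor^d=(\R/\Z)^d$. The flux is a measure $\mu=\mu_t\otimes dt$ on $\Tor^d\times(-T,T)$ such that $\mu_t=\sum_i\varphi_i\delta_{X_i}$ is a probability measure for a.e.\ $t$. Its internal energy and its total energy are
\[
I(\mu,(a,b))=\int_a^b\sum_i\Big[\varphi_i^{\frac{d-1}{d}}+\varphi_i|\dot X_i|^2\Big]dt,\qquad
E_{s,T}(\mu)=I(\mu,(-T,T))+\sum_\pm\|\mu_{\pm T}-1\|_{\dot H^{-s}}^2 .
\]
The physical parameters are $d=2$ and $s=1/2$. For these, Conti, Otto and Serfaty conjectured that the irrigated measure $\mu_T$ of a minimizer has dimension $8/5$, see \cite[Section 1.1]{DGR}. For general parameters we set
\begin{equation}\label{e:exponents}
\alpha=\frac{2d(d+1-2s)}{2d+1},\qquad \bar\alpha=\min(\alpha,d),\qquad \beta=\frac{d+2s}{3d+2(1-s)} .
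\end{equation}
Then $\alpha<d$ exactly when $s>1/4$. The prediction of \cite{CGK} is that $\dim\mu_T=\bar\alpha$ and that, for $s>1/4$, the energy in a boundary layer of thickness $\eps$ is of order $\eps^\beta$.

The following was known. In the physical case, De Philippis, Goldman and Ruffini \cite{DGR} showed that the bound $I(\mu,(T-\eps,T))\les\eps^{3/7}$ would imply the conjecture. They obtained the exponent $1/3$, which places the dimension in $[3/2,2]$. In \cite[Theorem 1.1]{CGK} the prediction is proved for $s\le1/4$. For $d=1$ and $s>1/4$, it is shown there that $\mu_T$ can be upper Ahlfors regular only with an exponent at most $\bar\alpha$, and lower Ahlfors regular only with an exponent at least $\bar\alpha$. More recently, Cosenza, Goldman and Otto \cite{CGO} proved, for a blown-up version of the physical model, that a locally Ahlfors regular irrigated measure has dimension at most $8/5$. In both works, Ahlfors regularity is a hypothesis. Here it is a conclusion.

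\begin{thm}\label{thm:main}
Let $d\ge1$, $s\in(0,1)$, $T>0$ and let $\mu$ be a minimizer of $E_{s,T}$. Then
\[
\dim\mu_T=\bar\alpha .
\]
If $s>1/4$, then $\mu_T$ is $\alpha$-Ahlfors regular: there are $c=c(d,s,T)>0$ and $C=C(d,s)$ such that
\begin{equation}\label{e:ahlfors}
c\,r^\alpha\le\mu_T(B_r(x))\le C\,r^\alpha\qquad\text{for all }x\in\supp\mu_T\text{ and }r\in(0,1].
\end{equation}
\end{thm}

\begin{corollary}\label{cor:physical}
For $d=2$ and $s=1/2$, the measure $\mu_T$ is comparable to the restriction of $\mathcal H^{8/5}$ to $\supp\mu_T$. This set has Hausdorff and Minkowski dimension $8/5$.
\end{corollary}

\begin{remark}
We do not assume $\mu$ to be symmetric, and the same statements hold for $\mu_{-T}$. In \cite{DGR} the boundary term carries a positive prefactor. Our proofs apply unchanged to that functional, with constants that also depend on the prefactor.
\end{remark}

Theorem \ref{thm:main} follows from two results. The first bounds the mass of balls from above.

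\begin{thm}\label{thm:upper}
Let $\mu$ be a minimizer of $E_{s,T}$. There is $C=C(d,s)$ such that for all $x\in\Tor^d$ and $r\in(0,1]$,
\[
\mu_T(B_r(x))\le C\begin{cases} r^\alpha&\text{if }s>1/4,\\ r^d\log(e/r)&\text{if }s=1/4,\\ r^d&\text{if }s<1/4.\end{cases}
\]
In particular, $\mu_T$ has a bounded density if $s<1/4$.
\end{thm}

We do not know whether the logarithm is needed for $s=1/4$. The second result contains the sharp local scaling law and the bound from below.

\begin{thm}\label{thm:local}
Let $s>1/4$ and let $\mu$ be a minimizer of $E_{s,T}$. There are $c,C>0$, depending only on $d$, $s$ and $T$, such that
\begin{align}
c\,\eps^\beta\le I(\mu,(T-\eps,T))&\le C\eps^\beta&&\text{for }\eps\in(0,T],\label{e:local}\\
\mu_T(B_r(x))&\ge c\,r^\alpha&&\text{for }x\in\supp\mu_T,\ r\in(0,1].\label{e:lower}
\end{align}
If $d\ge2$, the constants do not depend on $T$ in the ranges $\eps\le\min(1,T)$ and $r\le\min(1,T)^{(1+\beta)/2}$.
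\end{thm}

In the physical case, \eqref{e:local} is the $\eps^{3/7}$ law asked for in \cite{DGR}.

We now describe the proofs. The approach of \cite{DGR,CGK} goes from energy bounds to the dimension. We go the other way, and start from the potential $u=(-\Delta)^{-s}(\mu_T-1)$ (up to a constant factor). Our competitor sends an additional mass $m$ along one trajectory of the minimizer. Near the boundary, this mass leaves the trajectory and spreads over the ball $B_R(x)$ around its endpoint $x$. By concavity, the cost of the shared part of the journey is controlled by the first variation. The new tree is built in the frame that moves with the trajectory, and it has mean zero, so the unknown velocity of the trajectory drops out. Choosing $m=R^\alpha$ gives
\[
u(x)-\frac1{|B_R|}\int_{B_R(x)}u\les R^{\alpha-d+2s}\qquad\text{for $\mu_T$-a.e.\ }x .
\]
A mean value formula turns this one-sided estimate into Theorem \ref{thm:upper}. It follows that $u$ is H\"older continuous. We then use the same competitor again, this time with a tree that goes straight to the boundary. This bounds the energy of almost every single trajectory, and yields Theorem \ref{thm:local} for $d\ge2$. For $d=1$ two further arguments are needed, because the perimeter only counts branches and because the kernel of $(-\Delta)^{-s}$ has no power singularity when $s\ge1/2$.

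Several ingredients come from earlier work. The first variation with respect to mass is a version of Santambrogio's landscape function \cite{San}, and we claim no novelty for Lemma \ref{lem:EL}. Attaching a small tree to an existing network and estimating the cost by the landscape function is the method used by Pegon, Santambrogio and Xia \cite[Section 3]{PSX} for a shape optimization problem. Deducing density bounds from the behaviour of a potential on the support of its measure is familiar from obstacle problems \cite{Sil,CDM}. The dyadic tree of Lemma \ref{lem:tree}, the interpolation argument of Lemma \ref{lem:interp} and the equipartition argument at the end of the paper are variants of arguments in \cite{CGOS,DGR}.

The paper is organized as follows. Section \ref{sec:prelim} collects the Lagrangian formulation and some facts on potentials. In Section \ref{sec:comparison} we prove the comparison estimate, and we deduce Theorem \ref{thm:main} from Theorems \ref{thm:upper} and \ref{thm:local}. These two theorems are proved in Sections \ref{sec:upper} and \ref{sec:local}.

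\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $A\les B$ if $A\le CB$ with $C=C(d,s)$, and $A\les_T B$ if $C$ may also depend on $T$. On $\Tor^d$, $|x-y|$ is the distance and $B_r(x)$ the open ball. We denote by $\rho_R$ the uniform probability density on the ball of radius $R$ centered at the origin of $\R^d$, and by $\rho_{R,x}$ the projection to $\Tor^d$ of its translate by $x$. The density of $\rho_{R,x}$ is $\les\max(R^{-d},1)$. In convolutions, functions and measures on $\Tor^d$ are extended periodically. For a measure $\zeta$ of total mass zero,
\[
\|\zeta\|^2=\|\zeta\|_{\dot H^{-s}}^2=\sum_{k\in\Z^d\setminus\{0\}}|k|^{-2s}|\widehat\zeta_k|^2 .
\]
As in \cite{CGK}, $\dim\nu$ is the common value, when it exists, of $\sup\{a\le d:\nu\ll\mathcal H^a\}$ and $\inf(\{a:\nu\perp\mathcal H^a\}\cup\{d\})$.

Besides \eqref{e:exponents}, we use the exponents
\[
q=1-\frac1d,\qquad \theta=\frac{d+2s}{2d+1}\in(0,1).
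\]
They satisfy
\begin{equation}\label{e:identities}
\theta=\alpha-d+2s=1-\frac{\alpha}{2d},\qquad \beta=\frac{\theta}{2-\theta}=\frac{2d-\alpha}{2d+\alpha},\qquad \frac{1+\beta}2=\frac1{2-\theta}.
\end{equation}
Moreover, $2s-\theta$ has the sign of $s-1/4$. The identities express the following balance:
\begin{equation}\label{e:balance}
\text{if }m=R^\alpha\text{ and }t=R^{2-\theta},\quad\text{then}\quad t\,m^{-1/d}=\frac{R^2}{t}=m\,R^{2s-d}=R^\theta=t^\beta .
\end{equation}

\subsection{The energy functional and its Lagrangian form}\label{sec:energy}

For a finite positive measure $\nu$, we set $P(\nu)=\sum_i\varphi_i^q$ if $\nu=\sum_i\varphi_i\delta_{X_i}$ with $\varphi_i>0$ and distinct $X_i$. We set $P(\nu)=\infty$ if $\nu$ is not purely atomic. The function $P$ is subadditive and $q$-homogeneous. If $\nu$ is a probability measure, then $P(\nu)\ge1$, and $P(\nu)\le N^{1/d}$ when $\nu$ consists of at most $N$ atoms. If $P(\nu)<\infty$ and $\nu'\ll\nu$, concavity of $a\mapsto a^q$ gives
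\begin{equation}\label{e:concave}
P(\nu')\le P(\nu)+q\int\nu(\{x\})^{-1/d}\,d(\nu'-\nu)(x).
\end{equation}
For $d=1$, this says that $\nu'$ has no more atoms than $\nu$.

The internal energy of a family $(\mu_t)$ of probability measures is
\[
I(\mu,(a,b))=\int_a^bP(\mu_t)\,dt+\min\Big\{\int_a^b\!\!\int|v|^2\,d\mu_t\,dt\ :\ \partial_t\mu+\nabla\cdot(v\mu)=0\Big\}.
\]
When it is finite, $t\mapsto\mu_t$ has a weakly continuous representative on $[a,b]$, which defines the traces. For the existence of minimizers of $E_{s,T}$ we refer to \cite{CGOS,DGR}.

It is convenient to work on one half of the sample and to let time be the distance to the boundary. Let $\Gamma=C([0,T];\Tor^d)$. For a probability measure $\eta$ on $\Gamma$, let $\eta_t$ be the law of $\gamma(t)$ under $\eta$, and set
\[
I_t(\eta)=\int_0^tP(\eta_\tau)\,d\tau+\int_\Gamma\int_0^t|\dot\gamma|^2\,d\tau\,d\eta,\qquad \F(\eta)=I_T(\eta)+\|\eta_0-1\|^2 .
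\]
The kinetic energy of a curve that is not in $H^1$ is $+\infty$. No condition is imposed at $t=T$.

\begin{lemma}\label{lem:lagrange}
If $\mu$ minimizes $E_{s,T}$, there is a minimizer $\eta$ of $\F$ such that $\eta_t=\mu_{T-t}$ and $I_t(\eta)=I(\mu,(T-t,T))$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
Let $v$ be the optimal velocity field for $\mu$ on $(-T,T)$. It is also optimal on every subinterval, since fields on adjacent time intervals can be glued. The superposition principle \cite[Theorem 8.2.1]{AGS}, applied after embedding the flat torus in $\R^{2d}$, gives a probability measure on absolutely continuous integral curves of $v$ whose time marginals are the $\mu_t$. Restrict these curves to $[0,T]$ and to $[-T,0]$, and parametrize them by the distance to the boundary. This gives measures $\eta$ and $\eta^-$ on $\Gamma$ such that $\eta$ satisfies the stated identities and $E_{s,T}(\mu)=\F(\eta)+\F(\eta^-)$.

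Conversely, if $\F(\eta')<\infty$, then $\mu'_t=\eta'_{T-|t|}$ solves the continuity equation, with velocity equal to the conditional mean of the velocities of the curves. By Jensen's inequality, $E_{s,T}(\mu')\le2\F(\eta')$. Hence $\F(\eta)+\F(\eta^-)\le2\inf\F$, and $\eta$ is a minimizer.
\end{proof}

\subsection{Negative Sobolev norms and potentials}

For $a>0$, let $h_a$ be the function on $\R^d$ with $\int h_a(y)e^{-2\pi i\xi\cdot y}dy=e^{-a|\xi|^{2s}}$. It is a mixture of Gaussians, hence a radial and radially decreasing probability density. It is smooth, and by \cite{BG} and scaling,
\begin{equation}\label{e:kernel}
h_{r^{2s}}(y)=r^{-d}h_1(y/r),\qquad (1+|y|)^{-d-2s}\les h_1(y)\les(1+|y|)^{-d-2s}.
\end{equation}
We write $S_a\nu=h_a*\nu$. If $\nu$ is a probability measure on $\Tor^d$, Fourier series show that $S_a\nu\les a^{-d/2s}$ for $a\le1$ and $\|S_a\nu-1\|_{C^1}\les e^{-a}$ for $a\ge1$. We define the potential and the truncated potential of $\nu$ at every point by
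\[
u_\nu=\int_0^\infty(S_a\nu-1)\,da,\qquad U_r^\nu=\int_0^{r^{2s}}S_a\nu\,da .
\]
The second definition makes sense for every positive measure, and $U^\nu_r$ is linear and monotone in $\nu$.

The function $u_\nu$ is lower semicontinuous, with $u_\nu\ge-C$ and $\|u_\nu\|_{L^1}\le C$. We have $u_\nu=G*\nu$ on $\Tor^d$, where $G=u_{\delta_0}$ is even and $\widehat G_k=|k|^{-2s}$ for $k\ne0$. Since $|k|^{-2s}=\int_0^\infty e^{-a|k|^{2s}}da$, we also have $\|\nu-1\|^2=\iint G(x-y)\,d\nu\,d\nu$. If this quantity is finite, then so is the corresponding quantity for every probability measure $\nu'\le C\nu$, because $G$ is bounded below. For two probability measures of finite energy,
\begin{equation}\label{e:expand}
\|\nu'-1\|^2=\|\nu-1\|^2+2\int u_\nu\,d(\nu'-\nu)+\|\nu'-\nu\|^2 .
\end{equation}

\begin{lemma}\label{lem:potential}
Let $r\in(0,1]$, $x\in\Tor^d$, and let $\nu,\nu'$ be probability measures.
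\begin{itemize}
\item[(a)] $U^\nu_r(x)\ges r^{2s-d}\nu(B_r(x))$.
\item[(b)] There is a probability measure $\pi_r$ on $(0,\infty)$, depending only on $d$, $s$ and $r$, such that $\pi_r([R,\infty))\les(r/R)^{2s}$ and, whenever $u_\nu(x)<\infty$,
\[
U_r^\nu(x)=r^{2s}+\int_0^\infty\big(u_\nu(x)-\rho_R*u_\nu(x)\big)\,d\pi_r(R).
\]
\item[(c)] If $2s<d$, then $\|\rho_{r,x}-1\|^2\les r^{2s-d}$.
\item[(d)] If $\nu$ and $\nu'$ are concentrated on $B_r(x)$, then
\[
\|\nu-\nu'\|^2\le\int U_r^\nu\,d\nu+\int U_r^{\nu'}\,d\nu'+Cr^{2s-d}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (a), note that $h_a(y)\ges r^{-d}$ when $|y|\le r$ and $r^{2s}/2\le a\le r^{2s}$.

For (b), the semigroup property gives $U_r^\nu=r^{2s}+u_\nu-h_{r^{2s}}*u_\nu$. Since $h_{r^{2s}}$ is radially decreasing, it can be written as $\int\rho_R\,d\pi_r(R)$ for a probability measure $\pi_r$. Finally, by \eqref{e:kernel},
\[
(1-2^{-d})\,\pi_r([R,\infty))\le\int_{|y|>R/2}h_{r^{2s}}\,dy\les(r/R)^{2s}.
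\]

For (c), we have $\|\rho_{r,x}-1\|^2\le\sup u_{\rho_{r,x}}\les1+\int_0^1\min(r^{-d},a^{-d/2s})\,da\les r^{2s-d}$.

For (d), write $\|\nu-\nu'\|^2=\int_0^\infty\int S_a(\nu-\nu')\,d(\nu-\nu')\,da$. For $a\le r^{2s}$, we discard the mixed terms, which are nonpositive. Since $|\widehat\nu_k-\widehat{\nu'}_k|\les r|k|$, the range $a\ge r^{2s}$ contributes at most
\[
Cr^2\sum_{k\neq0}|k|^{2-2s}e^{-(r|k|)^{2s}}\les r^{2s-d}.\qedhere
\]
\end{proof}

\subsection{A branching construction}

\begin{lemma}\label{lem:tree}
For $R,t>0$ there is a random curve $w:[0,\infty)\to\R^d$ such that $w(0)$ has law $\rho_R$, $w=0$ on $[t,\infty)$, $\E\,w(\tau)=0$ for all $\tau$, and
\[
\int_0^\infty|\dot w|^2\,d\tau\les\frac{R^2}{t},\qquad\int_0^tP\big(\textup{law of }w(\tau)\big)\,d\tau\les t .
\]
\end{lemma}

\begin{proof}
By scaling, assume $R=t=1$. Let $Y$ have law $\rho_1$. Let $Y_k$ be the conditional expectation of $Y$ given which of the $2^{dk}$ dyadic subcubes of $[-1,1)^d$ contains it. Then $Y_0=0$, $\E Y_k=0$ and $|Y_k-Y|\les2^{-k}$. Set $w(0)=Y$ and $w(3^{-k})=Y_k$, interpolate affinely, and let $w=0$ on $[1,\infty)$. The kinetic energy is $\les\sum_k3^k4^{-k}$. For $\tau\in[3^{-k-1},3^{-k}]$, $w(\tau)$ takes at most $2^{d(k+1)}$ values, so the perimeter is $\les\sum_k3^{-k}2^k$.
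\end{proof}

\emph{From now on}, $\mu$ is a minimizer of $E_{s,T}$, $\eta$ is given by Lemma \ref{lem:lagrange}, and
\[
\sigma=\eta_0=\mu_T,\qquad u=u_\sigma,\qquad U_r=U_r^\sigma .
\]
Compare $\eta$ with the law of the curve of Lemma \ref{lem:tree} for $R=t=1$, restricted to $[0,T]$ and projected to $\Tor^d$. Projection does not increase $P$, so $\F(\eta)\le T+C$. Since $P(\eta_t)\ge1$ for all $t$, we obtain
\begin{equation}\label{e:apriori}
I_T(\eta)\le T+C,\qquad\|\sigma-1\|^2\les1 .
\end{equation}

\section{From the first variation to the dimension of $\mu_T$}\label{sec:comparison}

\subsection{The landscape function}

Let $\varphi(\gamma,\tau)=\eta_\tau(\{\gamma(\tau)\})$ be the mass of the branch that carries $\gamma$ at time $\tau$. This is an upper semicontinuous function of $(\gamma,\tau)$. Since $P(\eta_\tau)=\int\varphi(\gamma,\tau)^{-1/d}d\eta$, for $\eta$-a.e.\ $\gamma$ we have $\varphi(\gamma,\tau)>0$ for a.e.\ $\tau$. We set
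\[
z_t(\gamma)=\int_0^{\min(t,T)}\Big(q\,\varphi(\gamma,\tau)^{-1/d}+|\dot\gamma(\tau)|^2\Big)d\tau,\qquad z=z_T .
\]
Both $z$ and $\gamma\mapsto u(\gamma(0))$ belong to $L^1(\eta)$.

\begin{lemma}\label{lem:EL}
There is $\lambda\in\R$ such that $z(\gamma)+2u(\gamma(0))=\lambda$ for $\eta$-a.e.\ $\gamma$.
\end{lemma}

\begin{proof}
Let $f$ be a bounded Borel function with $\int f\,d\eta=0$, and let $\zeta$ be the image of $f\eta$ under $\gamma\mapsto\gamma(0)$. Then $\|\zeta\|<\infty$. For small $\delta$ of either sign, \eqref{e:concave} and \eqref{e:expand} give
\[
0\le\F((1+\delta f)\eta)-\F(\eta)\le\delta\int\big(z(\gamma)+2u(\gamma(0))\big)f(\gamma)\,d\eta+\delta^2\|\zeta\|^2 .
\]
The integral therefore vanishes for every such $f$.
\end{proof}

We fix a $\sigma$-compact set of curves of full $\eta$-measure on which $z(\gamma)<\infty$, $\varphi(\gamma,\cdot)>0$ a.e., $\gamma(0)\in\supp\sigma$ and $z(\gamma)+2u(\gamma(0))=\lambda$. We call these curves \emph{good}. The set $X$ of their initial points has full $\sigma$-measure, and $u\le\lambda/2$ on $X$.

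\subsection{The comparison estimate}

\begin{proposition}\label{prop:graft}
There is $C_0=C_0(d)$ with the following property. Let $\gamma$ be a good curve and $x=\gamma(0)$. Let $R,t,m>0$, and let $\nu$ be a probability measure with $m\nu\le\sigma$. Then
\begin{equation}\label{e:graft1}
2\big(u(x)-\rho_R*u(x)\big)\le C_0\Big(t\,m^{-1/d}+\frac{R^2}{t}\Big)+m\|\rho_{R,x}-\nu\|^2 .
\end{equation}
If $t\le T$ and $y=\gamma(t)$, then also
\begin{equation}\label{e:graft2}
z_t(\gamma)\le2\big(\rho_R*u(y)-u(x)\big)+C_0\Big(t\,m^{-1/d}+\frac{R^2}{t}\Big)+m\|\rho_{R,y}-\nu\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1: Construction of a competitor.}
Let $t_1=\min(t,T)$. Let $\bar\gamma$ be an $H^1$ curve with $\bar\gamma=\gamma$ on $[t_1,T]$, and set $\bar x=\bar\gamma(0)$. With $w$ as in Lemma \ref{lem:tree}, let $\kappa$ be the law of $\bar\gamma+w$ on $[0,T]$. For $\xi\in\Gamma$ set $g(\xi)=m\frac{d\nu}{d\sigma}(\xi(0))\in[0,1]$. The competitor is
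\[
\eta'=(1-g)\eta+m\kappa .
\]
It is a probability measure, and $\eta'_0=\sigma+m(\rho_{R,\bar x}-\nu)$.

\step{Step 2: Energy estimate.}
For a.e.\ $\tau\in(t_1,T)$, the measure $\kappa_\tau=\delta_{\gamma(\tau)}$ sits on an atom of $\eta_\tau$, so \eqref{e:concave} applies to $\eta'_\tau$. For $\tau<t_1$, we first separate $m\kappa_\tau$ by subadditivity, and then apply \eqref{e:concave} to the rest. This gives
\[
\int_0^T\!\big(P(\eta'_\tau)-P(\eta_\tau)\big)d\tau\le-q\int\!\!\int_0^T\!\varphi(\xi,\tau)^{-1/d}d\tau\,g(\xi)\,d\eta(\xi)+mq\int_{t_1}^T\!\varphi(\gamma,\tau)^{-1/d}d\tau+Ctm^q .
\]
Since $\E w\equiv0$, the mixed term in $\E\int|\dot{\bar\gamma}+\dot w|^2$ vanishes. The kinetic energy therefore increases by at most
\[
-\int\!\!\int_0^T|\dot\xi|^2d\tau\,g(\xi)\,d\eta(\xi)+m\int_0^T|\dot{\bar\gamma}|^2d\tau+Cm\frac{R^2}t .
\]
By \eqref{e:expand}, the boundary energy changes by
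\[
-2\int u(\xi(0))\,g(\xi)\,d\eta(\xi)+2m\,\rho_R*u(\bar x)+m^2\|\rho_{R,\bar x}-\nu\|^2 .
\]

\step{Step 3: Conclusion.}
By Lemma \ref{lem:EL}, the three terms containing $g$ add up to $-m\lambda=-m(z(\gamma)+2u(x))$. By minimality, the total change in energy is nonnegative. Dividing by $m$, we find
\[
z_t(\gamma)+2u(x)\le\int_0^{t_1}|\dot{\bar\gamma}|^2d\tau+2\rho_R*u(\bar x)+C_0\Big(t\,m^{-1/d}+\frac{R^2}{t}\Big)+m\|\rho_{R,\bar x}-\nu\|^2 .
\]
The choice $\bar\gamma=\gamma$ gives \eqref{e:graft1}, since $z_t(\gamma)\ge\int_0^{t_1}|\dot\gamma|^2$. The choice $\bar\gamma(\tau)=\gamma(\max(\tau,t))$ gives \eqref{e:graft2}.
\end{proof}

\subsection{Proof of the main result}

Theorems \ref{thm:upper} and \ref{thm:local} are derived from Proposition \ref{prop:graft} in the next two sections. We first check that they imply the main result.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:physical}]
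If $s>1/4$, the two theorems give \eqref{e:ahlfors}. It is standard (see \cite[Theorems 5.7 and 6.9]{Mat}) that $\mu_T$ is then comparable to the restriction of $\mathcal H^\alpha$ to its support, and that the support has Hausdorff and Minkowski dimension $\alpha$. In particular $\dim\mu_T=\alpha$. For $d=2$ and $s=1/2$ we have $\alpha=8/5$. If $s\le1/4$, Theorem \ref{thm:upper} gives $\mu_T\ll\mathcal H^a$ for every $a<d$, so $\dim\mu_T=d$.
\end{proof}

\section{Upper Ahlfors regularity of the boundary measure}\label{sec:upper}

For $x\in X$ and $R>0$, set
\[
V_R(x)=u(x)-\rho_R*u(x).
\]
Since $\|u\|_{L^1}\les1$, we have
\begin{equation}\label{e:largeR}
V_R(x)\le V_{1/2}(x)+C\qquad\text{for }R\ge1/2 .
\end{equation}
Let $\omega(r)=r^\theta$ if $s>1/4$, $\omega(r)=r^{2s}\log(e/r)$ if $s=1/4$, and $\omega(r)=r^{2s}$ if $s<1/4$.

\begin{proposition}\label{prop:U}
For all $x\in X$ and $r\in(0,1]$, we have $U_r(x)\les\omega(r)$.
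\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We may assume $r\le1/2$ and $\sigma(B_r(x))>0$. Then $B_r(x)$ contains a point $x'\in X$. By Lemma \ref{lem:potential}(a) and Proposition \ref{prop:U},
\[
\sigma(B_r(x))\le\sigma(B_{2r}(x'))\les r^{d-2s}\omega(2r).
\]
Since $d-2s+\theta=\alpha$, this is the claimed bound.
\end{proof}

\subsection{The case $2s<d$}

This case includes every $d\ge2$.

\begin{proof}[Proof of Proposition \ref{prop:U} for $2s<d$]
Let $x\in X$ and $R\le1$. By \eqref{e:apriori} and Lemma \ref{lem:potential}(c), $\|\rho_{R,x}-\sigma\|^2\les R^{2s-d}$. We apply \eqref{e:graft1} with $\nu=\sigma$, $m=R^\alpha$ and $t=R^{2-\theta}$. By \eqref{e:balance}, this gives $V_R(x)\les R^\theta$. Together with \eqref{e:largeR}, we get $V_R(x)\les\min(R,1)^\theta$ for all $R>0$. Lemma \ref{lem:potential}(b) now yields
\[
U_r(x)\les r^{2s}+\int_0^\infty\min(R,1)^\theta\,d\pi_r(R)\les r^{2s}+\int_0^1R^{\theta-1}\min\big(1,(r/R)^{2s}\big)\,dR\les\omega(r).\qedhere
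\]
\end{proof}

\subsection{The case $d=1$ and $s\ge1/2$}

Here Lemma \ref{lem:potential}(c) fails, and the mass $m$ has to be taken from a neighbourhood of $x$. This is possible only if enough mass is present there. The next lemma handles the scales at which it is not.

\begin{lemma}\label{lem:light}
Let $d=1$. For $x\in X$ and $R\le1/2$, we have $V_R(x)\le V_{R/2}(x)+CR^{2s-1}\sigma(B_R(x))$.
\end{lemma}

\begin{proof}
We have $V_R-V_{R/2}=K*\sigma$ on $\Tor$, where $K=(\rho_{R/2}-\rho_R)*G$ is continuous. Since $\widehat\rho_R(k)=\sin(2\pi Rk)/(2\pi Rk)$,
\[
\|K\|_\infty\les\sum_{k\ne0}|k|^{-2s}\min\big((R|k|)^2,(R|k|)^{-1}\big)\les R^{2s-1}.
\]
It remains to show that $K\le0$ outside $B_R(0)$. The Fourier coefficients of $G''$ are $-4\pi^2|k|^{2-2s}$. Hence, in the sense of distributions,
\[
G''=4\pi^2\lim_{a\to0}\frac{\widetilde S_a\delta_0-\delta_0}{a},
\]
where $\widetilde S_a$ is defined like $S_a$ with $1-s$ in place of $s$. As $\widetilde S_a\delta_0\ge0$, the function $G$ is convex on $(0,1)$. The mean of a convex function over an interval with fixed center increases with the length of the interval. Thus $K\le0$ on $[R,1-R]$.
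\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:U} for $d=1$ and $s\ge1/2$]
For $r\le1$, let $M(r)=\sup_XU_r$. This is a nondecreasing function. It is bounded, because $U_r\le u+C\le\lambda/2+C$ on $X$. Let $\delta\in(0,1)$ be a parameter. The implicit constants below do not depend on $\delta$.

\step{Step 1: Estimate of $V_R$.}
We claim that for $x\in X$ and $R>0$,
\begin{equation}\label{e:Vdelta}
V_R(x)\les\delta^{-1}R^\theta+\delta M(\min(R,1)).
\end{equation}
By \eqref{e:largeR}, we may assume $R\le1/2$. Call a radius $R$ \emph{heavy} if $\sigma(B_R(x))>R^\alpha$.

Suppose first that $R$ is heavy. Let $\nu$ be the normalized restriction of $\sigma$ to $B_R(x)$, and let $m=\delta R^\alpha$, so that $m\nu\le\delta\sigma$. We have $U_R^{\rho_{R,x}}\les R^{2s-1}$. Hence Lemma \ref{lem:potential}(d) gives
\[
m\|\rho_{R,x}-\nu\|^2\le\delta\int U_R\,d\nu+CmR^{2s-1}\le\delta M(R)+CR^\theta .
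\]
Now \eqref{e:Vdelta} follows from \eqref{e:graft1} with $t=R^{2-\theta}$.

If $R$ is not heavy, Lemma \ref{lem:light} gives $V_R(x)\le V_{R/2}(x)+CR^\theta$. We keep halving the radius until we reach a heavy radius $R'$. Summing the geometric series gives $V_R(x)\le V_{R'}(x)+CR^\theta$, and \eqref{e:Vdelta} follows from the heavy case. If no heavy radius is ever reached, we use instead that $\limsup_{R'\to0}V_{R'}(x)\le0$, which holds by lower semicontinuity of $u$.

\step{Step 2: Absorption.}
For $\ell\in(0,1)$, the quantity $A_\ell=\sup_{r\le1}M(r)(r+\ell)^{-\theta}$ is finite. Since $\theta<2s$, we have $\int R^\theta d\pi_r\les r^\theta$. By Lemma \ref{lem:potential}(b) and \eqref{e:Vdelta},
\[
M(r)\les r^{2s}+\int_0^\infty\big(\delta^{-1}R^\theta+\delta A_\ell(R+\ell)^\theta\big)\,d\pi_r(R)\les(\delta^{-1}+\delta A_\ell)(r+\ell)^\theta .
\]
Therefore $A_\ell\les\delta^{-1}+\delta A_\ell$. Choosing $\delta=\delta(s)$ small gives $A_\ell\les1$. Letting $\ell\to0$, we obtain $M(r)\les r^\theta$.
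\end{proof}

\subsection{H\"older regularity of the potential}

\begin{lemma}\label{lem:holder}
Let $s>1/4$. For all $x,y\in\Tor^d$ and $r\in(0,1]$,
\[
U_r(x)\les r^\theta\qquad\text{and}\qquad|u(x)-u(y)|\les|x-y|^\theta .
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:upper}, the periodic extension of $\sigma$ gives mass $\les R^\alpha+R^d$ to every ball of radius $R$ in $\R^d$. Using \eqref{e:kernel} and a dyadic decomposition, for $a=r^{2s}\le1$ we get
\[
S_a\sigma\les r^{-d}\sum_{j\ge0}2^{-j(d+2s)}\big((2^jr)^\alpha+(2^jr)^d\big)\les r^{\alpha-d}=a^{\frac\theta{2s}-1}.
\]
Integrating in $a$ gives $U_r\les r^\theta$.

The function $h_1$ is radial, monotone, bounded and integrable, so $\nabla h_1\in L^1$. Thus for $a\le1$,
\[
|\nabla S_a\sigma|\le\|\nabla h_{a/2}\|_{L^1}\|S_{a/2}\sigma\|_\infty\les a^{\frac{\theta-1}{2s}-1}.
\]
Since $\theta<1$, the function $u-U_r=-r^{2s}+\int_{r^{2s}}^\infty(S_a\sigma-1)\,da$ is Lipschitz with constant $\les r^{\theta-1}$. We conclude by taking $r=\min(|x-y|,1)$.
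\end{proof}

\section{Local scaling laws and lower Ahlfors regularity}\label{sec:local}

In this section we prove Theorem \ref{thm:local}. Recall that $I(\mu,(T-t,T))=I_t(\eta)$.

\subsection{The lower bound for the energy}

\begin{lemma}\label{lem:interp}
Let $s\neq1/4$. For all $t\in(0,T]$, we have $I_t(\eta)\ges t^{\frac{2d-\bar\alpha}{2d+\bar\alpha}}$.
\end{lemma}

\begin{proof}
Choose $\tau\in(0,t)$ with $P(\eta_\tau)\le I_t(\eta)/t$, and write $\eta_\tau=\sum_i\varphi_i\delta_{X_i}$. By Theorem \ref{thm:upper}, there are radii $r_i\ges\varphi_i^{1/\bar\alpha}$ with $\sigma(B_{r_i}(X_i))\le\varphi_i/2$. So at least half of the mass that passes through $X_i$ at time $\tau$ starts at distance at least $r_i$ from $X_i$. By Jensen's inequality,
\[
t\,I_t(\eta)\ges\sum_i\varphi_i\,\varphi_i^{2/\bar\alpha}\ge\Big(\sum_i\varphi_i\,\varphi_i^{-1/d}\Big)^{-2d/\bar\alpha}\ge\Big(\frac{t}{I_t(\eta)}\Big)^{2d/\bar\alpha}.
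\]
Rearranging gives the claim.
\end{proof}

For $s>1/4$, the exponent equals $\beta$ by \eqref{e:identities}. This proves the lower bound in \eqref{e:local}, with a constant independent of $T$.

\begin{remark}
For $s<1/4$, the exponent is $1/3$, which matches the upper bound of \cite[Theorem 1.3]{DGR} and \cite[Section 3.2]{CGK}. Taking $t=T\le1$ also shows that the global upper bounds of \cite[Section 2]{CGK} are sharp when $2s<d$ and $s\ne1/4$.
\end{remark}

In the rest of the section, $s>1/4$. By \eqref{e:apriori} and monotonicity in $\eps$ and $r$, it is enough to prove the upper bound in \eqref{e:local} and the bound \eqref{e:lower} for $\eps$ and $r$ below thresholds that depend only on $d$, $s$ and $T$.

\subsection{The case $d\ge2$}

\begin{proof}[Proof of Theorem \ref{thm:local} for $d\ge2$]
Let $t\le\min(1,T)$ and $R=t^{1/(2-\theta)}=t^{(1+\beta)/2}$.

\step{Step 1: The energy of a single trajectory.}
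Let $\gamma$ be a good curve. We apply \eqref{e:graft2} with $\nu=\sigma$ and $m=R^\alpha$. Using \eqref{e:apriori}, Lemma \ref{lem:potential}(c), \eqref{e:balance} and Lemma \ref{lem:holder}, we obtain
\[
z_t(\gamma)\les|\gamma(t)-\gamma(0)|^\theta+R^\theta\le\big(t\,z_t(\gamma)\big)^{\theta/2}+t^\beta .
\]
Since $z_t(\gamma)$ is finite and $\beta=\theta/(2-\theta)$, Young's inequality gives
\begin{equation}\label{e:pathwise}
z_t(\gamma)\les t^\beta\qquad\text{for every good curve }\gamma .
\end{equation}
As $q\ge1/2$, integration with respect to $\eta$ gives $I_t(\eta)\le2\int z_t\,d\eta\les t^\beta$.

\step{Step 2: The mass of balls.}
By \eqref{e:pathwise} and the Cauchy--Schwarz inequality, there is $C_1=C_1(d,s)\ge1$ such that every good curve $\xi$ satisfies
\[
|\xi(\tau)-\xi(0)|<C_1R\qquad\text{for all }\tau\le t .
\]
Fix a good curve $\gamma$. By \eqref{e:pathwise} and $q>0$, there is $\tau\in(0,t)$ with $\varphi(\gamma,\tau)^{-1/d}\les t^{\beta-1}=R^{-\alpha/d}$. Every good curve that passes through $\gamma(\tau)$ at time $\tau$ starts in $B_{2C_1R}(\gamma(0))$. Hence
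\[
\sigma(B_{2C_1R}(\gamma(0)))\ge\varphi(\gamma,\tau)\ges R^\alpha .
\]
Now let $x\in\supp\sigma$ and $r\le\min(1,T)^{(1+\beta)/2}$. Choose a good curve that starts in $B_{r/2}(x)$, and take $R=r/(4C_1)$. This gives $\sigma(B_r(x))\ges r^\alpha$.
\end{proof}

\subsection{The case $d=1$}

Now $q=0$, so $z_t$ is only the kinetic energy and carries no information on the masses of the branches. We argue by induction from large to small scales. Note that $\alpha=2-2\theta$.

\begin{proof}[Proof of Theorem \ref{thm:local} for $d=1$]
For $r\in(0,1]$ and $0<c\le\min(1,T^2)$, consider the property
\begin{equation}\label{e:H}
\sigma(B_r(x))\ge c\,r^\alpha\qquad\text{for all }x\in\supp\sigma .\tag{$H_{c,r}$}
\end{equation}
The implicit constants in Steps 1 and 2 do not depend on $c$, $r$ or $T$.

\step{Step 1: Confinement of the trajectories.}
Assume \eqref{e:H}. Let $\gamma$ be a good curve and $x=\gamma(0)$. Let $t\in(0,T]$ be such that $y=\gamma(t)$ satisfies $|y-x|\le r/8$. We apply \eqref{e:graft2} with $m=cr^\alpha$, with $\nu$ the normalized restriction of $\sigma$ to $B_r(x)$, and with $R=br$. Here $b\in(0,1/2)$ is a fixed number with $C_0b^2\le1/128$.

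Both $\nu$ and $\rho_{R,y}$ are concentrated on $B_r(x)$, and $m\nu\le\sigma$. By Lemmas \ref{lem:potential}(d) and \ref{lem:holder},
\[
m\|\rho_{R,y}-\nu\|^2\les\sup U_r+mr^{2s-1}\les r^\theta\qquad\text{and}\qquad\rho_R*u(y)-u(x)\les r^\theta .
\]
Therefore
\begin{equation}\label{e:z1d}
z_t(\gamma)\le\frac{r^2}{128\,t}+C\Big(r^\theta+\frac{t}{c\,r^\alpha}\Big).
\end{equation}

Let $t_r=\delta c^{1/2}r^{2-\theta}$ with $\delta\in(0,1)$, so that $t_r\le T$. We claim that if $\delta=\delta(s)$ is small enough, then every good curve satisfies
\begin{equation}\label{e:confine}
|\gamma(t)-\gamma(0)|<r/8\qquad\text{for all }t\le t_r .
\end{equation}
Otherwise, there is $t\le t_r$ at which this distance equals $r/8$. Then $z_t(\gamma)\ge r^2/(64t)$, and \eqref{e:z1d} gives
\[
r^2\les t_r\,r^\theta+\frac{t_r^2}{c\,r^\alpha}=(\delta c^{1/2}+\delta^2)\,r^2 .
\]
This is impossible for small $\delta$. We fix such a $\delta$.

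\step{Step 2: From scale $r$ to scale $r/2$.}
We show that \eqref{e:H} implies $(H_{c,r/2})$ if $c\le c_0(s)$. Suppose instead that for some $x\in\supp\sigma$,
\[
0<\Phi:=\sigma(B_{r/2}(x))<c\,(r/2)^\alpha .
\]
By \eqref{e:H}, the set $D=B_r(x)\setminus B_{r/2}(x)$ satisfies $\sigma(D)\ge(2^\alpha-1)\Phi$. We remove the curves that start in $B_{r/2}(x)$ and give their mass to those that start in $D$:
\[
\eta'=(1+f)\eta,\qquad f(\gamma)=-\mathbf 1_{B_{r/2}(x)}(\gamma(0))+\frac{\Phi}{\sigma(D)}\mathbf 1_D(\gamma(0)).
\]

Since $\eta'_\tau\ll\eta_\tau$, we have $P(\eta'_\tau)\le P(\eta_\tau)$ for a.e.\ $\tau$. For $\tau\le t_r$, \eqref{e:confine} shows that
\[
\eta_\tau(B_{r/4}(x))\ge\sigma(B_{r/8}(x))>0\qquad\text{and}\qquad\eta'_\tau(B_{r/4}(x))=0 .
\]
So at least one atom disappears at a.e.\ time $\tau\le t_r$, and the perimeter drops by at least $t_r$.

By Lemma \ref{lem:EL}, the change in kinetic energy and the linear term in \eqref{e:expand} add up to $\lambda\int f\,d\eta=0$. Let $\nu$ and $\nu'$ be the normalized restrictions of $\sigma$ to $B_{r/2}(x)$ and to $D$. Both $\Phi\nu$ and $\Phi\nu'$ are bounded by $C\sigma$. By minimality and Lemmas \ref{lem:potential}(d) and \ref{lem:holder},
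\[
\delta c^{1/2}r^{2-\theta}=t_r\le\Phi^2\|\nu-\nu'\|^2\les\Phi\,r^\theta+\Phi^2r^{2s-1}\les c\,r^{\alpha+\theta}=c\,r^{2-\theta}.
\]
This is a contradiction if $c\le c_0(s)$ with $c_0(s)\le 1$ small enough.

Take $c=\min(c_0,T^2)$. The property $(H_{c,1})$ holds because $B_1(x)=\Tor$. By induction, \eqref{e:H} holds for all $r=2^{-j}$. After replacing $c$ by $2^{-\alpha}c$, it holds for all $r\in(0,1]$. This proves \eqref{e:lower}.

\step{Step 3: The local energy.}
Let $t\le\delta c^{1/2}$, and define $r\in(0,1]$ by $t=t_r$. By \eqref{e:confine}, the estimate \eqref{e:z1d} applies to every good curve. It gives $z_t(\gamma)\les_Tr^\theta\les_Tt^\beta$. Hence
\[
\mathcal K:=\int_\Gamma\int_0^t|\dot\gamma|^2\,d\tau\,d\eta\les_Tt^\beta .
\]

It remains to bound the perimeter. By \eqref{e:apriori}, there is $t_0\in(0,T)$ with $P(\eta_{t_0})\le1+C/T$. We reparametrize all curves in the same way: they run through $[0,t]$ at double speed, through $[t,T]$ at the original speed, and they pause for a duration $t/2$ on reaching the original time $t_0$. The total duration is still $T$, and the boundary measure is unchanged. By minimality,
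\[
0\le-\frac12\int_0^tP(\eta_\tau)\,d\tau+\mathcal K+\frac t2P(\eta_{t_0}).
\]
Since $\beta<1$ and $t\le1$, we conclude that $I_t(\eta)\le3\mathcal K+(1+C/T)\,t\les_Tt^\beta$.
\end{proof}

\end{document}
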